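\documentclass[11pt,leqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\far}{\mathrm{far}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

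\title[Infinite volume dynamics of quantum hard spheres]{Infinite volume dynamics of quantum hard spheres and of other singular gases in continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thermodynamic limit, hard spheres, singular interactions, Lieb--Robinson bounds, KMS states, periodic boundary conditions.}

\begin{abstract}
We construct the time evolution of an infinitely extended Bose or Fermi gas in $\R^d$ whose pair potential may have a hard core, jumps, or a repulsive singularity of Coulomb or Lennard-Jones type. The potential has to be measurable, bounded below, superstable and rapidly decaying, and to grow at most like a power near the core. We start from Gibbs states with periodic boundary condition and prove a bound of Ruelle type for them. The main step shows that on these states the Hamiltonian acts like a sum of bounded, strictly local operators, with errors that are an arbitrarily high negative power of their norms. No high moments of the momentum are used. It follows that whenever the Gibbs states converge, all their time-dependent correlation functions converge as well. The limit is given by a group of automorphisms of the von Neumann algebra generated by the time zero observables, and it satisfies the KMS condition. All positive temperatures, chemical potentials and dimensions are covered.
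\end{abstract}

\maketitle

\section{Introduction}

The Heisenberg equation
\begin{equation}\label{eq:heis}
\frac{d}{dt}A_t=i[H,A_t],\qquad H=\sum_i(-\Delta_i-\mu)+\sum_{i<j}V(x_i-x_j),
\end{equation}
governs a gas of bosons or fermions in $\R^d$ with pair potential $V$ and chemical potential $\mu$. The standard example is the gas of hard spheres, where $V=\infty$ for $|x|\le a$ and $V=0$ elsewhere. For finitely many particles, \eqref{eq:heis} is solved by the spectral theorem. For a gas of positive density filling $\R^d$, it is an old question whether \eqref{eq:heis} defines a time evolution, since neither the number of particles in a bounded region nor their speed is bounded. The algebraic theory of equilibrium states \cite{HHW67} presupposes that it does.

In classical mechanics, equilibrium dynamics was constructed in \cite{Lan75}, \cite{MPP75} and, for hard spheres, in \cite{Ale76}. The traditional quantum substitute is to take limit points of time-dependent Green's functions \cite[Section 6.3.4]{BR97}. Park \cite{Par84}, \cite{Par85} did this for superstable Bose gases. The Hilbert space reconstructed in this way may be much larger than the one generated at time zero, so nothing guarantees that the observables at time $t$ are determined by those at time $0$. For lattice bosons this defect was removed by Deuchert, Lampart and Lemm \cite{DLL25}, using state-dependent Lieb--Robinson bounds in the spirit of \cite{KVS24}. Theirs is the result closest to ours; see also \cite{LS26} for anharmonic lattices.

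In the continuum, the dynamics has been constructed for fermions with an ultraviolet cutoff in the interaction \cite{NT90}, \cite{GNRS20}, \cite{HLS23}. For bounded continuous potentials without cutoff, Buchholz \cite{Buc18} and Siebert \cite{Sie24} obtain automorphisms of enlarged algebras on Fock space. The KMS condition for thermodynamic limits of Gibbs states is left open in \cite{Sie24}; see \cite{Buc26} for harmonically confined bosons. Norm continuity in time fails even for fermions \cite{Sie26}. None of these constructions of a dynamics admits a hard core or a singular potential.

In this article we solve the problem for hard spheres and for a large class of singular potentials. Let us say what we mean by a solution. Let $\omega_L$ and $\tau^L_t$ be the Gibbs state and the Heisenberg evolution on a torus of side $L$. Suppose that $\omega_L\to\omega$ along some sequence. Let $(\cH_\omega,\pi,\Omega)$ be the GNS representation of $\omega$, and let $\cM$ be the von Neumann algebra generated by the local time zero observables. We look for a continuous group $(\tau_t)_{t\in\R}$ of automorphisms \emph{of $\cM$} such that, along the same sequence,
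\begin{equation}\label{eq:green}
\omega_L\big(\tau^L_{t_1}(A_1)\cdots\tau^L_{t_k}(A_k)\big)\longrightarrow
\big\langle\Omega,\tau_{t_1}(\pi(A_1))\cdots\tau_{t_k}(\pi(A_k))\Omega\big\rangle
\end{equation}
for all local observables and all times.

Our starting point is the way in which Conrad and Grothaus \cite{CG08}, following \cite{GKR07}, construct the Langevin dynamics of infinitely many classical particles with singular and discontinuous forces. They run the finite system on a torus in its Gibbs measure and prove a Ruelle bound that is uniform in the volume. This bound allows them to replace the generator, in the mean, by bounded local functions. By stationarity, the replacement is equally good at all times. We carry this scheme over to \eqref{eq:heis}. Here it yields more than a weak solution, because a sum of bounded local operators obeys the Lieb--Robinson bound \cite{LR72}. The price is a quantitative requirement. Terms of norm $\lambda$ spread an observable over a volume of order $(\lambda t)^d$, and the errors made in this volume add up. So the error of each term has to be a high negative power of its norm.

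For singular potentials one cannot hope to achieve this by cutting off momenta. The wave functions of hard spheres have a kink at contact, which produces a power tail in the momentum, and a momentum cutoff does not even respect the core. The way out is that these large momenta are not independent degrees of freedom. We split off the particles of a box without separating particles that nearly touch. The high energy part of the split state solves an equation that is elliptic, because a local operation cannot extract much energy from a Gibbs state. Solving it recursively in a nested family of boxes expresses the high energy part, to any order, as a \emph{bounded} local operator applied to the state itself.

Several tools are borrowed. The splitting combines geometric localization in Fock space \cite{DG99} with cluster partitions of unity as in $N$-body scattering theory \cite{Gra90}. The recursion is a relative of the Feshbach and Schrieffer--Wolff methods. Our Ruelle bound is of the kind proved in \cite{Rue70} and \cite{Par84}; we derive it from a variant of the energy--entropy inequality \cite[Theorem 5.3.15]{BR97} with the weights of Agmon \cite{Agm82}. Truncating a Hamiltonian on a given state is also the strategy of \cite{KVS24}, \cite{DLL25}, and operators weighted on both sides by the state appear in \cite{YL22}.

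The main results are the following.
\begin{itemize}
\item A Ruelle bound for the local particle number and for the number of near contacts, uniform in the volume, and the existence of locally normal limit states. (Theorem \ref{thm:RB}, Corollary \ref{cor:compact}.)
\item Approximation of the local energies by bounded local operators to arbitrary order. (Theorem \ref{thm:bounded}.)
\item An almost linear light cone in the Gibbs state. (Theorem \ref{thm:cone}.)
\item Construction of $(\tau_t)$, the convergence \eqref{eq:green} and the KMS condition, for every limit state. (Theorem \ref{thm:main}.)
\end{itemize}
They hold for both statistics, all $d\ge1$, $0<\beta<\infty$ and $\mu\in\R$, under the conditions of Section \ref{sub:cond}. We use neither uniqueness of the limit state nor decay of correlations. Slowly decaying tails, such as the $|x|^{-6}$ tail of the untruncated Lennard-Jones potential, are not covered.

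\section{Local operators on Fock space}

We write $\Lambda_\rho(z)=z+(-\rho,\rho)^d$ and $\Lambda_\rho=\Lambda_\rho(0)$. For large integers $L$ let $\T=\R^d/L\Z^d$. Cubes are also regarded as subsets of $\T$, and $|\cdot|$ is the Euclidean distance in $\R^d$ or in $\T$.

Fix one of the two statistics. For a Borel set $\Lambda$, the Fock space $\cF(\Lambda)$ consists of the sequences $\psi=(\psi_N)_{N\ge0}$ of symmetric, resp.\ antisymmetric, functions on $\Lambda^N$, with the norm $\|\psi\|^2=\sum_N\|\psi_N\|_2^2/N!$. We write $\psi(X)$ for the value at a tuple $X$, and $\psi(X_1,X_2)$ for the value at a concatenation. If $\theta(X_1,X_2)$ is symmetric in each tuple, then
\begin{equation}\label{eq:subsets}
\|\theta(X_1,X_2)\psi(X_1,X_2)\|^2_{\cF\otimes\cF}=\Big\langle\psi,\sum_{S\subset X}|\theta(S,X\setminus S)|^2\,\psi\Big\rangle .
\end{equation}
In particular, concatenation identifies $\cF(\Lambda')$ with $\cF(\Lambda)\otimes\cF(\Lambda'\setminus\Lambda)$ for $\Lambda\subset\Lambda'$.

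An operator $B:\cX\otimes\cF(\Lambda)\to\cX'\otimes\cF(\Lambda)$, with auxiliary Hilbert spaces $\cX,\cX'$, is called \emph{localized in $\Lambda$}. Through the above identification it also acts when $\Lambda$ is replaced by a larger set, such as $\R^d$ or $\T$. Let $\fA(\Lambda)$ be the algebra of all bounded operators on $\cF(\Lambda)$. It contains the Weyl operators, resp.\ the Fermi fields, of $\Lambda$. An element that conserves the particle number commutes with the algebras of disjoint sets.

We denote by $N_\Lambda$ the number of particles in $\Lambda$, by $n_k$ the number in $k+[0,1)^d$, and by $T=-\sum_i\Delta_i$ the kinetic energy. For a cube $\Lambda$, the second quantized Neumann Laplacian $T_\Lambda$ has the form $\sum_i\|1_\Lambda(x_i)\nabla_i\psi\|^2$. It is localized in $\Lambda$, and $T_\Lambda+N_\Lambda$ has compact resolvent on $\cF(\Lambda)$.

\section{Ruelle bound for Gibbs states with periodic boundary condition}

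\subsection{Conditions on the potential}\label{sub:cond}

Throughout, $V:\R^d\to\R\cup\{\infty\}$ is measurable and even and satisfies the following conditions.
\begin{enumerate}
\item[(BB)] (\emph{bounded below}) $\inf V>-\infty$.
\item[(C)] (\emph{core}) There are $a\ge0$, $p\ge0$ and $C$ such that $V(x)=\infty$ for $|x|<a$ and $V(x)\le C+C(|x|-a)^{-p}$ for $|x|>a$.
\item[(RD)] (\emph{rapid decay}) For every $m$ one has $|V(x)|\le C_m|x|^{-m}$ for $|x|\ge a+1$.
\item[(SS)] (\emph{superstability}) There are $A_*>0$ and $B_*$ such that all finite configurations satisfy $\sum_{i<j}V(x_i-x_j)\ge\sum_{k\in\Z^d}(A_*n_k^2-B_*n_k)$.
\end{enumerate}

\begin{remark}
Condition (SS) follows from the others if $a>0$. It also holds if $V\ge0$ and $V\ge c>0$ near the origin. Thus hard spheres, square wells with a hard core, soft spheres and the Yukawa potential $e^{-|x|}/|x|$ are admitted. So is the truncated Lennard-Jones potential in $d=3$, which is superstable by \cite[Proposition 1.4]{Rue70}.
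\end{remark}

Constants may depend on $d,V,\beta,\mu$, but never on $L$.

\subsection{The gas in a periodic domain}

On $\T$ we use $V_L=\sum_{k\in\Z^d}V(\cdot+Lk)$. For large $L$ it satisfies (SS) with the constants $A_*$ and $B_*+1$. As in \cite{CG08}, this is seen by applying (SS) to $j^d$ periodic copies of a configuration, dividing by $j^d$ and letting $j\to\infty$.

A configuration is \emph{admissible} if $|x_i-x_j|>a$ for all $i\ne j$. Let $\Pi$ be the indicator function of this event, $\Pi_\Lambda$ the same for the particles in $\Lambda$, and $\cH=\Pi\cF(\T)$. Every Hamiltonian of the form \eqref{eq:heis} is defined, for each particle number, as the Friedrichs extension from the test functions on the admissible set. Its domain consists of those $\psi$ in the form domain for which the differential expression, taken in the sense of distributions on the admissible set, is square integrable. For $a=0$ and $d\ge2$ this is the usual form sum. (If $V$ is bounded, one may also call every configuration admissible. This makes a difference only for $d=1$, and the proofs are the same.)

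\begin{lemma}\label{lem:cut}
Divide $N$ distinguishable particles into blocks. Let $H^\otimes$ be the sum of the Hamiltonians of the blocks, and let $V_\times$ be the interaction between different blocks. Let $\theta$ be smooth with bounded derivatives, and suppose that $\theta=0$ whenever two particles of different blocks have distance at most $a+\ell$, where $\ell>0$. Then multiplication by $\theta$ maps $D(H)$ into $D(H^\otimes)$ and $D(H^\otimes)$ into $D(H)$, and
\[
H^\otimes\theta-\theta H=-2\nabla\theta\cdot\nabla-\Delta\theta-\theta V_\times,\qquad
H\theta-\theta H^\otimes=-2\nabla\theta\cdot\nabla-\Delta\theta+\theta V_\times .
\]
\end{lemma}

\begin{proof}
On the support of $\theta$ the two admissible sets agree and $V_\times$ is bounded. Hence $\theta$ maps test functions to test functions in both directions, continuously in the form norms. The identities are the product rule.
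\end{proof}

From now on $H$ is the Hamiltonian on $\cH$ with potential $V_L$. By (SS), $Z=\Tr e^{-\beta H}$ is finite. We put
\[
\Psi=Z^{-1/2}e^{-\beta H/2},\qquad\omega_L(A)=\langle\Psi,A\Psi\rangle .
\]
Here $\Psi$ is regarded as a unit vector in the Hilbert space $\cK$ of Hilbert--Schmidt operators from $\cH$ to $\cF(\T)$. Let $(\psi_\nu)$ be an orthonormal basis of $\cH$ with definite particle numbers and $H\psi_\nu=e_\nu\psi_\nu$. Operators act on $\xi\in\cK$ through its columns $\xi\psi_\nu$, and quadratic forms are summed over the columns. Identities with unbounded operators are always meant column by column.

The algebra $\fA$ of \emph{local observables} consists of those $A\in\bigcup_\rho\fA(\Lambda_\rho)$ that commute with $\Pi_{\Lambda_\rho}$ for all large $\rho$. This is no condition if $a=0$. For large $L$ such an $A$ leaves $\cH$ invariant, and we set $\tau^L_t(A)=e^{itH}Ae^{-itH}$ on $\cH$. For any $A\in\fA(\Lambda_\rho)$ and $\Lambda=\Lambda_{\rho+a+1}$ we have $\Pi=\Pi_\Lambda\Pi_{\Lambda_\rho^c}$. Hence
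\begin{equation}\label{eq:compress}
A^\circ:=\Pi_\Lambda A\Pi_\Lambda\in\fA,\qquad A^\circ=\Pi A\quad\text{on }\cH .
\end{equation}

\subsection{The Ruelle bound}\label{sub:RB}

For $z\in\T$ and $r\ge1$ define
\[
w(x)=\tfrac12\big(1+|x-z|/r\big)^{-d-3},\qquad
\cE(\psi)=\sum_i\|w(x_i)^{1/2}\nabla_i\psi\|^2+\sum_kw(k)\|n_k\psi\|^2 .
\]

\begin{lemma}\label{lem:ratio}
There are $c_0,r_0,C>0$ such that $\Tr e^{-\beta(H-c_0\cE)}\le e^{Cr^d}Z$ for $r\ge r_0$ and $L\ge20r$.
\end{lemma}

\begin{proof}
Put $w_i=w(x_i)$, $N_w=\sum_iw_i$ and
\[
(I\psi)(X_1,X_2)=\prod_{x\in X_1}\sqrt{w(x)}\prod_{y\in X_2}\sqrt{1-w(y)}\;\psi(X_1,X_2).
\]
By \eqref{eq:subsets}, $I$ is an isometry from $\cH$ into $\cF(\T)\otimes\cH$. The form $T_1=I^*(T\otimes1)I$ equals $\sum_i\|\nabla_i(\sqrt{w_i}\psi)\|^2$. Since $|\nabla w|\le Cw/r$, the IMS formula gives, on test functions,
\[
H\ge I^*(1\otimes H)I+T_1-CN_w+\sum_{i<j}(w_i+w_j-w_iw_j)V_L(x_i-x_j).
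\]
Let $u=2w-w^2\ge w$. Then $w_i+w_j-w_iw_j=\min(u_i,u_j)+\delta_{ij}$, where
\[
0\le\delta_{ij}\le|w_i-w_j|\le Cr^{-1}(1+|x_i-x_j|)^{d+3}\min(w_i,w_j).
\]
By (BB) and (RD), the terms with $\delta_{ij}$ contribute at least $-Cr^{-1}\sum_kw(k)n_k^2$. For the other terms, apply (SS) to the particles with $u_i>s$ and integrate over $s\in(0,1)$. This gives at least $A_*(1-C/r)\sum_kw(k)n_k^2-CN_w$. The kinetic part of $\cE$ is at most $2T_1+CN_w$. With $c_0=\frac14\min(1,A_*)$ we obtain, for large $r$,
\[
H-c_0\cE\ge I^*(1\otimes H)I+\tfrac12T_1+\tfrac14A_*\sum_kw(k)n_k^2-CN_w .
\]
Let $v(x)=1+|x-z|/r$. Since $\sum_kw(k)v(k)^2\le Cr^d$, completing squares shows that the last two terms are at least $\sum_iw_iv(x_i)-Cr^d$. Therefore
\[
H-c_0\cE\ge I^*\big(d\Gamma(-\tfrac12\Delta+v)\otimes1+1\otimes H\big)I-Cr^d .
\]
As $v\ge1$, for both statistics we have $\log\Tr e^{-\beta d\Gamma(-\Delta/2+v)}\le C\Tr e^{-\beta(-\Delta/2+v)}$. This is at most $Cr^d$ by the Golden--Thompson inequality. The min-max principle completes the proof.
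\end{proof}

Put $\ell=r^{-d}$. Fix $\zeta\in C_c^\infty(\Lambda_4;[0,1])$ with $\zeta=1$ on $\Lambda_3$, and let $\zeta_z=\zeta((\cdot-z)/r)$. Let $\eta$ be smooth with values in $[0,1]$, equal to $1$ for $|x|\le a+2\ell$ and to $0$ for $|x|\ge a+3\ell$, with $|\partial^k\eta|\le C_k\ell^{-k}$. Define
\[
M_z=r^{-d}\sum_i\zeta_z(x_i)^2\quad\text{if }a=0,\qquad
M_z=\sum_{i\ne j}\zeta_z(x_j)^2\eta(x_i-x_j)^2\quad\text{if }a>0 .
\]
So $M_z$ measures the local density or the number of near contacts. With $\kappa=r^d$ for $a=0$ and $\kappa=\ell^{-2}$ for $a>0$, we have on admissible configurations
\begin{equation}\label{eq:M}
\kappa M_z\le C\cE,\qquad|\nabla M_z|^2\le C\kappa M_z .
\end{equation}
For $a=0$ this follows from $n_k\le n_k^2$ and the chain rule. For $a>0$ each particle has a bounded number of neighbours within distance $a+3$, which gives the second inequality. For the first we use in addition that a test function vanishes at $|x_i-x_j|=a$. Hence the integral of $|\psi|^2$ over $a<|x_i-x_j|<a+3\ell$ is at most $C\ell^2$ times that of $|\nabla_i\psi|^2$.

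We write $\cE(\psi;M_z>t)$ for $\cE(\psi)$ with all integrals restricted to $\{M_z>t\}$.

\begin{theorem}\label{thm:RB}
There are $C,c>0$ such that for $r\ge r_0$, $L\ge20r$ and $t\ge0$
\[
\cE(\Psi)\le Cr^d,\qquad\omega_L(M_z>t)\le Ce^{-ct},\qquad\cE(\Psi;M_z>t)\le Cr^de^{-ct}.
\]
\end{theorem}

\begin{proof}
Let $0\le f\le1$ be a symmetric function of the configuration that is Lipschitz for each particle number. Put $H_1=H-c_0\cE$. Since $\psi_\nu$ is an eigenfunction of $H$,
\[
c_0\cE(f\psi_\nu)=\big\||\nabla f|\psi_\nu\big\|^2+\langle f\psi_\nu,(e_\nu-H_1)f\psi_\nu\rangle .
\]
Apply $x\le\lambda+\beta^{-1}e^{\beta(x-\lambda)}$ to $x=e_\nu-H_1$ and sum with the weights $e^{-\beta e_\nu}/Z$. The exponential term gives $\beta^{-1}e^{-\beta\lambda}\Tr(fe^{-\beta H_1}f)/Z$. By Lemma \ref{lem:ratio}, for every $s\ge0$,
\begin{equation}\label{eq:cacc}
c_0\cE(f\Psi)\le\omega_L(|\nabla f|^2)+(Cr^d+s)\,\omega_L(f^2)+\beta^{-1}e^{-\beta s}.
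\end{equation}
The choice $f=1$ proves the first claim, and the others for bounded $t$.

For large $t$ take $f=\exp(-\delta(t-M_z)_+)$. Then $\nabla f$ is bounded, so both sides of \eqref{eq:cacc} are finite. By \eqref{eq:M}, $\omega_L(|\nabla f|^2)\le C\delta^2\cE(f\Psi)$, which is absorbed on the left for a small fixed $\delta$. Using \eqref{eq:M} again and $\kappa\ge r^d$, we get
\begin{equation}\label{eq:agmon}
\omega_L(M_zf^2)\le Cr^{-d}\cE(f\Psi)\le C_1\big((1+s)\,\omega_L(f^2)+e^{-\beta s}\big).
\end{equation}
On the other hand, $\omega_L(f^2)\le e^{-\delta t}+\frac2t\omega_L(M_zf^2)$. Choosing $1+s=t/(4C_1)$ yields $\omega_L(f^2)\le Ce^{-ct}$. Then \eqref{eq:agmon} gives $\cE(f\Psi)\le Cr^de^{-ct}$ with a smaller $c$. Finally, $f=1$ on $\{M_z>t\}$.
\end{proof}

\subsection{Limits of the Gibbs states}

\begin{corollary}\label{cor:compact}
For all cubes $\Lambda\subset\T$ and all $k$,
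\[
\omega_L(T_\Lambda)\le C|\Lambda|,\qquad\omega_L(N_\Lambda^k)\le C_k(1+|\Lambda|)^k .
\]
For fixed $\Lambda$, the density matrices of the $\omega_L$ on $\cF(\Lambda)$ form a relatively compact set in trace norm. Hence every sequence $L\to\infty$ has a subsequence along which $\omega_L$ converges in norm on each $\fA(\Lambda)$. The limit is a translation invariant, locally normal state.
\end{corollary}

\begin{proof}
The bounds follow from Theorem \ref{thm:RB} with $r=r_0$ and translation invariance. For $a>0$ the second bound is trivial. Compactness follows because $T_\Lambda+N_\Lambda$ has compact resolvent, and a diagonal argument gives the subsequence.
\end{proof}

\section{Approximation of the dynamics by bounded local Hamiltonians}

Fix $\varepsilon\in(0,1)$. Let $R$ be large and $L\ge30R$, and put
\[
r=\lfloor R^{\varepsilon/(3\gamma+5)}\rfloor,\qquad\ell=r^{-d},\qquad n=r^{d+1},\qquad E=r^{2\gamma+2}.
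\]
Here $\gamma\ge2d+3$ depends only on $d$ and $p$. It is chosen so large that the fixed powers of $n/\ell$ arising in Lemmas \ref{lem:split} and \ref{lem:h} are $o(r^\gamma)$. A quantity is \emph{negligible} if it is $O(r^{-m})$ for every $m$, uniformly in $L$. This property survives multiplication by powers of $R$. Constants may now depend on $\varepsilon$.

\subsection{Good configurations}

A configuration is \emph{good} if it is admissible and $M_z<3\sqrt r$ for all $z\in r\Z^d\cap\Lambda_{6R}$. A \emph{chain} is a sequence of particles with consecutive distances at most $a+2\ell$. For large $R$, good configurations have two properties.
\begin{enumerate}
\item[(G1)] A cube of side $O(r)$ in $\Lambda_{5R}$ contains at most $n$ particles, and $N_{\Lambda_{5R}}\le R^{d+1}$.
\item[(G2)] A chain starting at $x\in\Lambda_{5R}$ stays in $\Lambda_r(x)$.
\end{enumerate}
Indeed, each cube $\Lambda_r(z)$ contains $O(r^{d+1/2})$ particles. A chain violating (G2) has at least $r/(a+2\ell)$ distinct particles in some $\Lambda_{3r}(z)$, which forces $M_z\ge r/(a+2)$.

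Let $F$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
g=\prod_{z\in r\Z^d\cap\Lambda_{6R}}F(M_z/\sqrt r),\qquad\Phi=g\Psi .
\]
Then $g$ is localized in $\Lambda_{7R}$, and $\Phi$ is supported on good configurations.

Let $V^{(r)}=V1_{\{|x|\le r\}}$. We obtain $H'$ from $H$ by using $V^{(r)}$ instead of $V_L$ for all pairs with a particle in $\Lambda_{4R}$. Let $w_R$ and $\cE_R$ be the objects of Section \ref{sub:RB} with centre $0$ and scale $R$. By (RD), the multiplication operator $U=H-H'$ satisfies
\begin{equation}\label{eq:U}
|U|\le\delta\,N_{\Lambda_{4R}}\sum_jw_R(x_j)\qquad\text{with negligible }\delta .
\end{equation}
On $\Pi\cK$ we define the self-adjoint operator
\[
\cL\xi=H'\xi-\xi H .
\]
Functions of $\cL$ are extended by $0$ to the orthogonal complement of $\Pi\cK$. We put $Q=1(\cL\ge-E/2)$ and $Q^-=1(\cL<-E/2)$, so that $Q+Q^-=\Pi$.

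\begin{lemma}\label{lem:good}
The quantities $\|\Psi-\Phi\|$, $\omega_L(|\nabla g|^2)$ and $\|\cL\Phi\|$ are negligible, and $\Tr e^{-\beta H'}\le2Z$.
\end{lemma}

\begin{proof}
We have $\cL\Phi=-2\nabla g\cdot\nabla\Psi-(\Delta g)\Psi-U\Phi$ and $1-g\le\sum_z1(M_z>\sqrt r)$. A derivative of the factor of $g$ with index $z$ vanishes unless $\sqrt r<M_z<2\sqrt r$. It involves only particles at which the weight $w$ with centre $z$ and scale $r$ is bounded below. On that set, $|\nabla M_z|$ is bounded by a power of $r$, and $|\Delta M_z|^2$ by a power of $r$ times $\sum_kw(k)n_k^2$. Since there are at most $CR^d$ factors, Theorem \ref{thm:RB} disposes of all terms except $U\Phi$.

By \eqref{eq:U} and the Cauchy--Schwarz inequality, $|U|\le\delta'\sum_kw_R(k)n_k^2$ with negligible $\delta'$. By (G1), $U^2$ obeys a bound of the same form on good configurations. So $\|U\Phi\|^2\le\delta'\cE_R(\Psi)$ is negligible. Finally, $H'\ge H-\delta'\cE_R$. Convexity of $s\mapsto\log\Tr e^{-\beta(H-s\cE_R)}$ and Lemma \ref{lem:ratio} give $\Tr e^{-\beta H'}\le e^{C\delta'R^d}Z$.
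\end{proof}

The next lemma says that a local operation cannot lower the energy by much.

\begin{lemma}\label{lem:passive}
Let $B:\cF(\T)\to\cX\otimes\cF(\T)$ be a contraction localized in a cube of side $O(r)$ in $\Lambda_{4R}$. Then $\|\cL Q^-B\Phi\|$, and hence $\|Q^-B\Phi\|$, is negligible, uniformly in $B$ and $\cX$.
\end{lemma}

\begin{proof}
We first show that, for a contraction $B$ localized in any cube $\Lambda$,
\begin{equation}\label{eq:passive}
\|1(\cL<-\lambda)B\Psi\|\le C_m\lambda^{-m}\qquad\text{for }\lambda\ge(2+|\Lambda|)^4 .
\end{equation}
Let $P=1(N_\Lambda\le\sqrt\lambda)\,1(T_\Lambda\le\lambda^{2m+1})$. By Corollary \ref{cor:compact}, $\|(1-P)\Psi\|\le C_m\lambda^{-m}$. Counting Neumann modes shows that $P$ has rank at most $\lambda^{C_m\sqrt\lambda}$ on $\cF(\Lambda)$. Let $B_j\in\fA(\Lambda)$ be the components of $BP$ in an orthonormal basis of $\cX$. Bounding operator norms by Hilbert--Schmidt norms gives $\sum_j\|B_j\|^2\le\operatorname{rank}P$. If $\psi'_k$, $e'_k$ are the eigenvectors and eigenvalues of $H'$, then
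\[
\|1(\cL<-\lambda)B_j\Psi\|^2=\frac1Z\sum_{e'_k-e_\nu<-\lambda}|\langle\psi'_k,B_j\psi_\nu\rangle|^2e^{-\beta e_\nu}
\le e^{-\beta\lambda}\,\frac{\Tr e^{-\beta H'}}{Z}\,\|B_j\|^2 .
\]
Summing over $j$ and using Lemma \ref{lem:good} proves \eqref{eq:passive}.

Now $\|\cL Q^-B\Phi\|\le\sum_\lambda2\lambda\|1(\cL<-\lambda)B\Phi\|$, where $\lambda$ runs through $E/2,E,2E,\dots$ For $\lambda\le R^{5d}$, replace $\Phi$ by $\Psi$ at negligible cost and use \eqref{eq:passive}. For larger $\lambda$, apply \eqref{eq:passive} to $Bg$ and $\Lambda_{7R}$.
\end{proof}

\subsection{Splitting off the particles of a box}

Let $G$ be the Hamiltonian with potential $V^{(r)}$ on $\Pi\cF(\R^d)$. Let $\cG$ be the subspace of $\Pi\cF(\R^d)$ with at most $n$ particles. On $\cG$ we have $T\le G+Cn^2$, and so
\begin{equation}\label{eq:G}
1+T\le G+E/2\qquad\text{on }\cG .
\end{equation}
Fix a smooth even function $\alpha$ with values in $[0,\pi/2]$, equal to $\pi/2$ for $|x|\le a+\ell$ and to $0$ for $|x|\ge a+2\ell$, with $|\partial^k\alpha|\le C_k\ell^{-k}$.

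Let $\Lambda=\Lambda_\rho(z)$ be a cube with $\Lambda^+:=\Lambda_{\rho+5r}(z)\subset\Lambda_{4R}$. Take smooth functions $\chi',\chi''$ with values in $[0,1]$ and uniformly bounded derivatives. We require $\chi'=1$ on $\Lambda_{\rho+3r}(z)$ and $\chi'=0$ outside $\Lambda_{\rho+4r}(z)$, and $\chi''=0$ on $\Lambda_{\rho+r}(z)$ and $\chi''=1$ outside $\Lambda_{\rho+2r}(z)$. Let $\varphi$ be smooth on $[0,\infty)$ with $0\le\varphi(s)\le s^{-1/2}$, and with $\varphi(s)=s^{-1/2}$ for $s\ge1$. Define
\begin{gather*}
\vartheta(X_1,X_2)=\prod_{x\in X_1}\chi'(x)\prod_{y\in X_2}\chi''(y)\prod_{x\in X_1,\,y\in X_2}\cos\alpha(x-y),\\
\Sigma(X)=\sum_{S\subset X}\vartheta(S,X\setminus S)^{2n},\qquad
\theta(X_1,X_2)=\vartheta(X_1,X_2)^n\,\varphi\big(\Sigma(X_1\cup X_2)\big).
\end{gather*}
The \emph{splitting} of $\Lambda$ is the operator
\[
J:\cF(\T)\to\cF(\R^d)\otimes\cF(\T),\qquad(J\psi)(X_1,X_2)=\theta(X_1,X_2)\,\psi(X_1,X_2).
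\]
By \eqref{eq:subsets} it is a contraction. It assigns the particles in $\Lambda$ to $X_1$ and those outside $\Lambda^+$ to $X_2$, and apart from this $\theta$ depends on neither group. Thus $J$ is localized in $\Lambda^+$, with auxiliary space $\cF(\R^d)$. It conserves the total particle number and does not depend on $L$.

\begin{lemma}\label{lem:split}
\begin{enumerate}
\item[(i)] $J^*J\psi=\psi$ if $\psi$ is supported on good configurations, and $\Pi J^*=J^*(\Pi\otimes\Pi)$. If $B$ is localized in $\Lambda$, then $JB=(B\otimes1)J$, and $B$ commutes with $J^*J$.
\item[(ii)] For each particle number, $J$ maps $D(H')$ into $D(G+H')$ and $J^*$ maps $D(G+H')$ into $D(H')$, where $G$ acts on the first factor and $H'$ on the second. Moreover,
\[
(G+H')J=JH'+W,\qquad H'J^*=J^*(G+H')+W^\sharp ,
\]
with first order differential operators $W,W^\sharp$ that are localized in $\Lambda^+$ and independent of $L$.
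\item[(iii)] If $\psi$ has at most $n$ particles in $\Lambda^+$, and $\xi$ is supported on $|X_1|+|X_2\cap\Lambda^+|\le n$, then
\begin{gather*}
\|W\psi\|\le r^\gamma\|(1+T_{\Lambda^+})^{1/2}\psi\|,\qquad
\|W^\sharp\xi\|\le r^\gamma\|(1+T\otimes1+1\otimes T_{\Lambda^+})^{1/2}\xi\|,\\
\|(1\otimes T_{\Lambda^+})^{1/2}J\psi\|\le\|T_{\Lambda^+}^{1/2}\psi\|+r^\gamma\|\psi\| .
\end{gather*}
For any other bound on the particle number, the same holds with some constant independent of $L$ in place of $r^\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) $J^*J$ is multiplication by $\Sigma\varphi(\Sigma)^2$. Let $X$ be good, and let $S$ consist of the particles joined by a chain to a particle in $\Lambda_{\rho+2r}(z)$. By (G2), $\vartheta(S,X\setminus S)=1$, so $\Sigma(X)\ge1$. On the support of $\theta$, the configuration $X_1\cup X_2$ is admissible exactly if $X_1$ and $X_2$ are. For the last claim, factor $\cF(\Lambda)$ out of the domain of $J$ and out of $\cF(\R^d)$. Then $J$ acts as the identity on this factor.

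(ii) This is Lemma \ref{lem:cut}.

(iii) At most $2^n$ sets $S$ contribute to $\Sigma$. By H\"older's inequality,
\[
\sum_S\vartheta(S,X\setminus S)^{2n-j}\le2^{j/2}\Sigma^{1-j/(2n)}\le4(1+\Sigma)\qquad\text{for }0\le j\le4 .
\]
A partial derivative of $\vartheta$ of order $k\le2$ is bounded by $C(n/\ell)^k$, and $|\varphi^{(k)}(s)|\le C(1+s)^{-k-1/2}$. The product and chain rules now give
\[
\sum_S|\partial^k\theta(S,X\setminus S)|^2\le C(n^2/\ell)^{2k}\qquad\text{for }k\le2 .
\]
Also $|V_\times|\le Cn^2\ell^{-p}$ on the support of $\theta$. The estimates follow from \eqref{eq:subsets} and the Cauchy--Schwarz inequality. The last sentence holds because $\theta$ and $\theta V_\times$ do not depend on $L$.
\end{proof}

\subsection{The high energy part of the split state}

Fix $z\in\Lambda_{3R}$. For $l\ge1$ let $\Lambda^{(l)}=\Lambda_{5lr}(z)$, let $J_l$ be its splitting, and put
\[
D_l=(1+T_{\Lambda^{(l)}}/E)^{1/2}.
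\]
Only values of $l$ that are bounded independently of $R$ and $L$ will occur. In particular, $J_l\Phi\in\cG\otimes\Pi\cK$ by (G1). In this subsection and the next, $G$ is restricted to $\cG$, and its functions are extended by $0$ to $\cF(\R^d)$.

Call an operator \emph{proper} if it is localized in some $\Lambda^{(l)}$, does not depend on $L$, and conserves the total particle number. Its auxiliary spaces are tensor products of copies of $\cF(\R^d)$, whose particles are included in the count. For a vector $\xi$ we write
\[
\xi\in\cO_m(s)\quad\text{if}\quad\|\xi-B\Phi\|\le Csr^{-m}\ \text{ for a proper $B$ with }\|B\|\le Cs .
\]
The constant $C$ and the index $l$ may depend on $m$ and on the indices of the cubes used to define $\xi$, but not on $R$, $L$ or $z$. Proper operators of norm $s'$ map $\cO_m(s)$ into $\cO_m(ss')$, and
\begin{equation}\label{eq:gain}
\cO_m(s/r)\subset\cO_{m+1}(s).
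\end{equation}

\begin{proposition}\label{prop:main}
For all $m$ and $l$ one has $(G+E)J_l\Phi\in\cO_m(E)$.
\end{proposition}

\begin{proof}
On $\cF(\R^d)\otimes\cK$ the operators $G$ and $\cL$ commute. Put
\[
P_m=1(G\ge4^mE),\qquad\cR=G\,(G+\cL)^{-1}P_0\,Q .
\]
Then $\|\cR\|\le2$. We prove the following three statements, for all $l$, by induction on $m$.
\begin{enumerate}
\item[(A$_m$)] $D_l\Phi\in\cO_m(1)$.
\item[(B$_m$)] $\cR P_mB\Phi\in\cO_m(\|B\|)$, uniformly for bounded proper $B:\cF(\T)\to\cF(\R^d)\otimes\cF(\T)$ localized in $\Lambda^{(l)}$.
\item[(C$_m$)] $GP_mJ_l\Phi\in\cO_m(E/r)$.
\end{enumerate}
Statements (A$_0$) and (B$_0$) hold with the approximant $0$, since $\|D_l\Phi\|\le C$ by Corollary \ref{cor:compact} and Lemma \ref{lem:good}.

We note two consequences. Since $\cR$ is bounded, (B$_m$) implies that $\cR P_m$ maps $\cO_m(s)$ into itself. Next, let $Y$ be proper and localized in $\Lambda^{(l)}$, with $\|Y\psi\|\le s\|D_l\psi\|$ whenever $\psi$ has at most $n$ particles in $\Lambda^{(l)}$. Then (A$_m$) implies
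\begin{equation}\label{eq:first}
Y\Phi=YD_l^{-1}1(N_{\Lambda^{(l)}}\le n)\,D_l\Phi\in\cO_m(s).
\end{equation}
Below we write $J=J_l$, and $W,W^\sharp$ are the corresponding operators.

\emph{Step 1: (A$_m$) and (B$_m$) imply (C$_m$).} By Lemma \ref{lem:split}(ii),
\begin{equation}\label{eq:elliptic}
(G+\cL)J\Phi=W\Phi+J\cL\Phi=:\xi .
\end{equation}
Since $r^\gamma E^{1/2}=E/r$, Lemma \ref{lem:split}(iii), \eqref{eq:first} and Lemma \ref{lem:good} give $\xi\in\cO_m(E/r)$. Applying $Q$ and $Q^-$ to \eqref{eq:elliptic}, we find
\[
GP_mJ\Phi=\cR P_m\xi+P_mQ^-\xi-P_m\cL Q^-J\Phi .
\]
The first term lies in $\cO_m(E/r)$ by (B$_m$). By Lemma \ref{lem:passive}, the second has norm $O(Er^{-m-1})$ and the third is negligible.

\emph{Step 2: (C$_m$) implies (A$_{m+1}$).} The operator $(G+E)1(G<4^mE)J$ is proper and has norm $O(E)$. With (C$_m$) and \eqref{eq:gain} this gives
\begin{equation}\label{eq:claim}
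(G+E)J\Phi\in\cO_{m+1}(E).
\end{equation}
By Lemma \ref{lem:split}(i),
\[
D_l\Phi=J^*\big(D_l(G+E)^{-1}\otimes1\big)(G+E)J\Phi ,
\]
and $\|D_l(G+E)^{-1}\|\le C/E$ by \eqref{eq:G}. This proves (A$_{m+1}$).

\emph{Step 3: (A$_m$), (B$_m$) and (C$_m$) imply (B$_{m+1}$).} We may assume that $\|B\|=1$ and $B=P_{m+1}B$. Since $B$ is localized in $\Lambda^{(l)}$, it can act on the particles split off by $J$. In this role, $\Pi B$ maps $\cG$ into $\cG\otimes\cG$. Let $G_0$ be the copy of $G$ on the first factor, which is the auxiliary space of $B$, and $G_1$ the copy on the second. By Lemma \ref{lem:split}(i),
\begin{equation}\label{eq:decomp}
\Pi B\Phi=J^*(\Pi B\otimes1)J\Phi=J^*bJ\Phi+\xi_1,
\end{equation}
where $b=\Pi B\,1(G<4^mE)$ and $\xi_1=J^*(\Pi BP_m\otimes1)J\Phi$. By (C$_m$), $\xi_1\in\cO_m(1/r)$.

The range of $b$ lies in the spectral subspace $G_0\ge4^{m+1}E$. There $G_0+G_1\ge3\cdot4^mE$, while $|G|\le4^mE$ on the range of $1(G<4^mE)$. Hence the series
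\[
c=\sum_{k\ge0}(G_0+G_1)^{-k-1}\,b\,G^k
\]
converges in norm, $\|(G_0+G_1)c\|\le3/2$, and
\[
(G_0+G_1)c-cG=b,\qquad\|G_0c\|+\|(G_1+E)c\|+E\|c\|\le C .
\]
The operator $c$ acts on auxiliary spaces only, so $J^*G_0cJ$ is proper and has norm $O(1)$. Lemma \ref{lem:split}(ii) and \eqref{eq:elliptic} give
\begin{equation}\label{eq:param}
(G_0+\cL)J^*cJ\Phi=J^*bJ\Phi+\xi_2,\qquad
\xi_2=(J^*cW+W^\sharp cJ)\Phi+J^*cJ\cL\Phi .
\end{equation}
By \eqref{eq:G}, $\|(1+T)^{1/2}c\|\le CE^{-1/2}$, where $T$ acts on the factor of $G_1$. If $\psi$ has at most $n$ particles in $\Lambda^{(l+1)}$, then Lemma \ref{lem:split}(iii) yields
\[
\|(J^*cW+W^\sharp cJ)\psi\|\le Cr^\gamma E^{-1/2}\|D_{l+1}\psi\|=Cr^{-1}\|D_{l+1}\psi\| .
\]
So $\xi_2\in\cO_m(1/r)$ by \eqref{eq:first} and Lemma \ref{lem:good}. All vectors in \eqref{eq:decomp} and \eqref{eq:param} lie in the range of $P_{m+1}$. Applying $\cR$, we obtain
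\[
\cR B\Phi=J^*G_0cJ\Phi-Q^-J^*G_0cJ\Phi+\cR P_m(\xi_1-\xi_2).
\]
The second term is negligible by Lemma \ref{lem:passive}. By (B$_m$), the third lies in $\cO_m(1/r)\subset\cO_{m+1}(1)$. This proves (B$_{m+1}$).

The induction is complete, and \eqref{eq:claim} is the assertion.
\end{proof}

\subsection{Local energies}

We decompose the Hamiltonian into local terms in which particles that nearly touch carry the same weight. For a graph $\Gamma$ on the set of particles, put
\[
\theta_\Gamma(X)=\prod_{\{i,j\}\in\Gamma}\sin\alpha(x_i-x_j)\prod_{\{i,j\}\notin\Gamma}\cos\alpha(x_i-x_j).
\]
Then $\sum_\Gamma\theta_\Gamma^2=1$. Let $\chi$ be smooth with $0\le\chi\le1$ and $|\nabla\chi|\le1$. For a set $S$ of particles let $\bar\chi_S$ be the mean of $\chi$ over $S$, and let $S(i,\Gamma)$ be the component of $i$ in $\Gamma$. Define
\[
\chi_i=\sum_\Gamma\theta_\Gamma^2\,\bar\chi_{S(i,\Gamma)},\qquad
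h_\chi=-\sum_i\nabla_i\cdot\chi_i\nabla_i-\mu\sum_i\chi_i+\frac12\sum_{i\ne j}\chi_iV_{ij}.
\]
We use this differential expression on the admissible set, both on $\T$ with the pair potential $V_{ij}$ of $H'$ and on $\R^d$ with that of $G$. It is linear in $\chi$, and for $\chi=1$ it is the Hamiltonian.

\begin{lemma}\label{lem:h}
Let $\hat H$ be $H'$ or $G$, restricted to $N\ge1$ particles. Then $h_\chi$ is symmetric on $D(\hat H)$, and
\[
\|h_\chi\psi\|\le C(N/\ell)^{\gamma_0}\big(\|\hat H\psi\|+\|\psi\|\big),
\]
where $\gamma_0$ depends only on $d$ and $p$.
\end{lemma}

\begin{proof}
The vector $(\theta_\Gamma)_\Gamma$ is a tensor product of unit vectors in $\R^2$, and each coordinate enters at most $N$ factors. So its partial derivatives of order $k\le2$ have $\ell^2$-norm at most $C(N/\ell)^k$. Let $\hat H_S$ be the Hamiltonian of the particles in $S$, and let $\hat H^\Gamma$ be the sum of $\hat H_S$ over the components $S$ of $\Gamma$. On the support of $\theta_\Gamma$, a pair interaction between different components is bounded by $C\ell^{-p}$. By Lemma \ref{lem:cut}, $\theta_\Gamma\psi\in D(\hat H^\Gamma)$, and by the product rule
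\[
h_\chi\psi=\sum_\Gamma\theta_\Gamma\sum_S\bar\chi_S\hat H_S\theta_\Gamma\psi+\xi,\qquad
\hat H^\Gamma\theta_\Gamma\psi=\theta_\Gamma\hat H\psi+\xi_\Gamma .
\]
Here $\|\xi\|$ and $(\sum_\Gamma\|\xi_\Gamma\|^2)^{1/2}$ are bounded by a fixed power of $N/\ell$ times $C(\|\nabla\psi\|+\|\psi\|)$. The $\hat H_S$ belonging to one graph commute and are bounded below. Therefore $\|\hat H_S\phi\|\le\|\hat H^\Gamma\phi\|+CN^2\|\phi\|$. The bound follows from the Cauchy--Schwarz inequality in $\Gamma$ and from $T\le\hat H+CN^2$.

If $\phi$ is a test function, integration by parts writes $\langle\phi,h_\chi\psi\rangle$ as a Hermitian form that is continuous in the form norm of $\hat H$. By density this identity holds for all $\phi\in D(\hat H)$, which proves symmetry.
\end{proof}

Let $(\chi^{(z)})_{z\in r\Z^d}$ be a smooth partition of unity on $\R^d$ with $\chi^{(z)}$ supported in $\Lambda_r(z)$ and $|\nabla\chi^{(z)}|\le1$. Write $h_z=h_{\chi^{(z)}}$.

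\begin{theorem}\label{thm:bounded}
For every $m$ there is $C_m$ with the following property. For large $R$ and each $z\in r\Z^d\cap\Lambda_{3R}$ there is a self-adjoint, number conserving $k_z\in\fA(\Lambda_{C_mr}(z))$, independent of $L$, such that
\[
\|k_z\|\le C_mr^{3\gamma+2},\qquad\|(h_z-k_z)\Phi\|\le C_mr^{-m}.
\]
\end{theorem}

\begin{proof}
By (G2), on good configurations $h_z$ involves only the particles in $\Lambda^{(1)}=\Lambda_{5r}(z)$. The function $\theta$ of $J=J_1$ does not depend on these particles. Hence $Jh_z\Phi=(h_z\otimes1)J\Phi$, and therefore
\[
h_z\Phi=h\Phi,\qquad h:=J^*(h_z\otimes1)J .
\]
Let $Y=(G+E)J$, defined on those $\psi$ for which $J\psi$ lies in $\cG\otimes\cF(\T)$ and in the domain of $G\otimes1$. This operator is closed and proper. By Lemma \ref{lem:h}, $h$ is symmetric on $D(Y)$ and $\|h\psi\|\le r^\gamma\|Y\psi\|$.

Given $m'$, Proposition \ref{prop:main} provides a proper $B$ with $\|B\|\le CE$ and $\delta:=\|(Y-B)\Phi\|\le CEr^{-m'}$. Regard $Y-B$ as a densely defined closed operator on the closure of $D(Y)$. Let $P$ be the spectral projection of $|Y-B|$ for $[0,1]$. It is proper, and
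\[
\|(Y-B)P\|\le1,\qquad\|(1-P)\Phi\|\le\delta,\qquad\|(Y-B)(1-P)\Phi\|\le\delta .
\]
Thus $\|hP\|\le Cr^\gamma E$ and $\|h(1-P)\Phi\|\le Cr^\gamma E\delta$. Put
\[
k_z=hP+(hP)^*-PhP .
\]
This operator is self-adjoint, its norm is at most $Cr^\gamma E$, and $k_zP=hP$. Therefore
\[
\|(h-k_z)\Phi\|=\|(h-k_z)(1-P)\Phi\|\le Cr^\gamma E^2r^{-m'} .
\]
It remains to choose $m'$ large.
\end{proof}

\subsection{The light cone}

We denote the trace norm by $\|\cdot\|_1$.

\begin{theorem}\label{thm:cone}
Assume (BB), (C), (RD) and (SS). Let $\varepsilon\in(0,1)$ and $m\ge1$. There are $C$ and $R_0$, and for each $R\ge R_0$ a self-adjoint, number conserving $K_R\in\fA(\Lambda_{2R})$, such that
\[
\big\|\Psi^*\big(\tau^L_t(A)-e^{itK_R}Ae^{-itK_R}\big)\Psi\big\|_1\le C\|A\|R^{-m}
\]
for all $A\in\fA\cap\fA(\Lambda_R)$, $|t|\le R^{1-\varepsilon}$ and $L\ge30R$.
\end{theorem}

\begin{proof}
Let $\|A\|=1$. Take the $k_z$ of Theorem \ref{thm:bounded} with an exponent $m'$ to be chosen. With sums over $z\in r\Z^d$, put
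\[
K=K_R=\sum_{z\in\Lambda_{3R/2}}k_z,\qquad K^+=\sum_{z\in\Lambda_{3R}}k_z,\qquad
h_\far=H'-\sum_{z\in\Lambda_{3R}}h_z .
\]
Then $A_s=e^{isK}Ae^{-isK}$ lies in $\fA(\Lambda_{2R})$.

Each $k_z$ commutes with all but a bounded number of the others. A sequence of overlapping supports that joins $\Lambda_R$ to the complement of $\Lambda_{3R/2}$ has at least $j=\lfloor cR/r\rfloor$ members. The Lieb--Robinson iteration \cite{LR72}, \cite[Section 6.2.1]{BR97} uses only these facts and the norms of the $k_z$. For $z\notin\Lambda_{3R/2}$ and $|s|\le R^{1-\varepsilon}$ it gives
\begin{equation}\label{eq:LR}
\|[k_z,A_s]\|\le C\|k_z\|\,\frac{(Cr^{3\gamma+2}|s|)^j}{j!}\le C\|k_z\|\,(C/r^2)^j .
\end{equation}
So $\|[K^+-K,A_s]\|$ is negligible.

Next, $h_\far=h_\chi$ for a function $\chi$ that vanishes on $\Lambda_{3R-r}$. By (G2), on good configurations $h_\far$ does not involve the particles in $\Lambda_{2R+5r}$. Let $J$ be the splitting of $\Lambda_{2R}$, and put $\phi_\nu=\Phi\psi_\nu$. Then $Jh_\far\phi_\nu=(1\otimes h_\far)J\phi_\nu$, whereas $JA_s=(A_s\otimes1)J$. By Lemmas \ref{lem:split} and \ref{lem:h},
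\begin{equation}\label{eq:far}
\langle h_\far\phi_\nu,A_s\phi_{\nu'}\rangle=\langle J\phi_\nu,(A_s\otimes h_\far)J\phi_{\nu'}\rangle=\langle\phi_\nu,A_sh_\far\phi_{\nu'}\rangle .
\end{equation}

Stationarity enters through the identity
\[
\Phi H=H'\Phi-\cL\Phi=h_\far\Phi+K^+\Phi+\Xi,\qquad
\Xi=\sum_{z\in\Lambda_{3R}}(h_z-k_z)\Phi-\cL\Phi .
\]
Here $\|\Xi\|\le CR^dr^{-m'}$. Let $\Theta(s)=e^{i(t-s)H}\Phi^*A_s\Phi\,e^{-i(t-s)H}$. Differentiating its matrix elements in the basis $(\psi_\nu)$ and using \eqref{eq:far}, we find
\[
\Theta'(s)=i\,e^{i(t-s)H}\big(\Phi^*[K-K^+,A_s]\Phi-\Xi^*A_s\Phi+\Phi^*A_s\Xi\big)e^{-i(t-s)H}.
\]
Hence
\[
\|\Theta(t)-\Theta(0)\|_1\le|t|\Big(\sup_{|s|\le|t|}\|[K-K^+,A_s]\|+2\|\Xi\|\Big)\le CR^{-m}
\]
if $m'$ is large. By Lemma \ref{lem:good}, replacing $\Phi$ by $\Psi$ costs a negligible error in trace norm. It turns $\Theta(0)$ into $\Psi^*\tau^L_t(A)\Psi$ and $\Theta(t)$ into $\Psi^*A_t\Psi$.
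\end{proof}

\section{The limit dynamics and the KMS condition}

Let $L\to\infty$ along any sequence for which $\omega_L$ converges on $\fA$, say to $\omega$. Such sequences exist by Corollary \ref{cor:compact}. All limits in $L$ are taken along this sequence. Let $(\cH_\omega,\pi,\Omega)$ be the GNS representation of $(\fA,\omega)$, and let $\cM=\pi(\fA)''$. Fix the operators $K_R$ of Theorem \ref{thm:cone} for $\varepsilon=\frac12$ and $m=1$, and write $\sigma^R_t(A)=e^{itK_R}Ae^{-itK_R}$.

\begin{theorem}\label{thm:main}
Assume (BB), (C), (RD) and (SS). Let $d\ge1$, $0<\beta<\infty$ and $\mu\in\R$, and consider bosons or fermions. There is a strongly continuous unitary group $(\cU_t)$ on $\cH_\omega$ with $\cU_t\Omega=\Omega$ such that $\tau_t=\cU_t(\cdot)\,\cU_t^*$ maps $\cM$ onto itself and the following holds.
\begin{enumerate}
\item[(i)] The convergence \eqref{eq:green} holds for all $A_1,\dots,A_k\in\fA$ and $t_1,\dots,t_k\in\R$.
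\item[(ii)] For $A\in\fA$, the operator $\tau_t(\pi(A))$ is the strong limit of $\pi(\sigma^R_t(A)^\circ)$ as $R\to\infty$, with the notation \eqref{eq:compress}.
\item[(iii)] $\langle\Omega,\cdot\,\Omega\rangle$ is a $(\tau,\beta)$-KMS state on $\cM$. In particular, $\Omega$ is separating for $\cM$, and $\tau$ is determined by $\omega$ and $\beta$.
\end{enumerate}
\end{theorem}

We have to pass from the weighted trace norm of Theorem \ref{thm:cone} to strong convergence. Call a bounded sequence of operators $Y=Y_L$ on $\cH$ \emph{tame} if for each $\delta>0$ there is a bounded sequence $B=B_L$ with
\[
\limsup_L\|Y\Psi-\Psi B\|\le\delta .
\]
Time translates of tame sequences are tame. So are products, since
\[
YY'\Psi-\Psi BB'=Y(Y'\Psi-\Psi B')+(Y\Psi-\Psi B)B'
\]
and $B'$ may be chosen before $B$.

\begin{lemma}\label{lem:tame}
Every $A\in\fA$ is tame, and $\lim_{t\to0}\limsup_L\|(\tau^L_t(A)-A)\Psi\|=0$.
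\end{lemma}

\begin{proof}
Let $\|A\|=1$ and $\delta>0$. Fix $R$ so large that $A\in\fA(\Lambda_{5r})$ and $\|\Psi-\Phi\|\le\delta$. Let $J$ be the splitting of $\Lambda_{5r}$. Then $A\Phi=J^*(\Pi A\Pi\otimes1)Jg\Psi$.

Let $P$ be the projection onto the part of $\Pi\cF(\R^d)$ where $G$ and the particle number are at most $\lambda$, and put $b=PAP$. The operators $J^*((\Pi A\Pi-b)\otimes1)Jg$ are uniformly bounded, localized in $\Lambda_{7R}$ and independent of $L$. They tend to $0$ strongly as $\lambda\to\infty$. By the compactness in Corollary \ref{cor:compact}, we can fix $\lambda$ such that $\xi=J^*bJ\Phi$ satisfies $\|A\Psi-\xi\|\le2\delta$ for all $L\ge30R$.

By Lemma \ref{lem:split}(ii),
\[
H\xi-\xi H=J^*[G,b]J\Phi+J^*b(W\Phi+J\cL\Phi)+W^\sharp bJ\Phi+U\xi .
\]
The first three terms are bounded uniformly in $L$ by Lemma \ref{lem:split}(iii), Corollary \ref{cor:compact} and Lemma \ref{lem:good}. On the support of $\xi$ the number $N_{\Lambda_{4R}}$ is bounded, so \eqref{eq:U} gives $|U|\le C+C\sum_{x_j\notin\Lambda_{4R}}w_R(x_j)$ there. This sum commutes with $J^*bJ$, so the last term is bounded by Theorem \ref{thm:RB}. Consequently,
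\[
\|(\tau^L_t(A)-A)\Psi\|\le4\delta+\|e^{itH}\xi e^{-itH}-\xi\|\le4\delta+C_\delta|t| ,
\]
which proves the second claim.

Let $f$ be a centred Gaussian density, and put $\bar A=\int f(t)\tau^L_t(A)\,dt$. If the variance is small, then $\|(\bar A-A)\Psi\|\le5\delta$. Moreover, $\bar A\Psi=\Psi B$ with $B=\int f(t+i\beta/2)\tau^L_t(A)\,dt$, whose norm is bounded independently of $L$.
\end{proof}

\begin{lemma}\label{lem:strong}
For $A\in\fA$, $t\in\R$ and tame $Y$,
\[
\lim_{R\to\infty}\limsup_L\big\|\big(\tau^L_t(A)-\sigma^R_t(A)^\circ\big)Y\Psi\big\|=0 .
\]
\end{lemma}

\begin{proof}
We have $|\langle\Psi B',X\Psi B\rangle|\le\|B'\|\|B\|\|\Psi^*X\Psi\|_1$. So Theorem \ref{thm:cone} shows, for tame $Y$ and $Y'$, that
\begin{equation}\label{eq:weak}
\lim_{R\to\infty}\limsup_L\big|\big\langle Y'\Psi,(\tau^L_t(A)-\sigma^R_t(A))Y\Psi\big\rangle\big|=0 .
\end{equation}
Take $Y'=\tau^L_t(A)Y$, which is tame by Lemma \ref{lem:tame}. Then
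\[
\|(\tau^L_t(A)-\sigma^R_t(A))Y\Psi\|^2
=\|Y'\Psi\|^2-2\operatorname{Re}\langle Y'\Psi,\sigma^R_t(A)Y\Psi\rangle+\langle Y\Psi,\sigma^R_t(A^*A)Y\Psi\rangle .
\]
By \eqref{eq:weak}, applied to $A$ and to $A^*A$, we may replace $\sigma^R_t$ by $\tau^L_t$ in the limit. The right side then vanishes. Multiplying by $\Pi$ and using \eqref{eq:compress} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:strong} with $Y\in\fA$, the vectors $\pi(\sigma^R_t(A)^\circ)\pi(Y)\Omega$ converge as $R\to\infty$. Since $\|\sigma^R_t(A)^\circ\|\le\|A\|$, the strong limit
\[
\pi_t(A)=\lim_{R\to\infty}\pi\big(\sigma^R_t(A)^\circ\big)\in\cM
\]
exists. It satisfies $\pi_t(A^*)=\pi_t(A)^*$ and $\pi_0=\pi$.

In $\tau^L_{t_1}(A_1)\cdots\tau^L_{t_k}(A_k)\Psi$, replace the factors by $\sigma^R_{t_j}(A_j)^\circ$ one at a time, from left to right. In each step the product to the right is tame, so Lemma \ref{lem:strong} applies. For fixed $R$ the resulting product lies in $\fA$, so its expectation converges as $L\to\infty$. Letting $R\to\infty$ afterwards, we obtain
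\begin{equation}\label{eq:limit}
\lim_L\omega_L\big(\tau^L_{t_1}(A_1)\cdots\tau^L_{t_k}(A_k)\big)=\big\langle\Omega,\pi_{t_1}(A_1)\cdots\pi_{t_k}(A_k)\Omega\big\rangle .
\end{equation}

The left side is invariant under a common shift of the times. Therefore
\[
\cU_s\,\pi_{t_1}(A_1)\cdots\pi_{t_k}(A_k)\Omega=\pi_{t_1+s}(A_1)\cdots\pi_{t_k+s}(A_k)\Omega
\]
defines a unitary group on $\cH_\omega$ that fixes $\Omega$. By Lemma \ref{lem:tame} it is strongly continuous on the dense set $\pi(\fA)\Omega$, hence everywhere. We have $\cU_s\pi(A)\cU_s^*=\pi_s(A)\in\cM$ for all $s\in\R$, so $\tau_s$ maps $\cM$ onto itself. This proves (i) and (ii).

By \cite[Proposition 5.3.12]{BR97}, the KMS condition is equivalent to
\[
\int f(t)\langle\Omega,A\tau_t(B)\Omega\rangle\,dt=\int f(t+i\beta)\langle\Omega,\tau_t(B)A\Omega\rangle\,dt
\]
for all $A,B\in\cM$ and all $f$ with $\hat f\in C_c^\infty(\R)$. The corresponding identity holds for $\omega_L$ and $\tau^L$. By \eqref{eq:limit} and dominated convergence it holds for $A,B\in\pi(\fA)$. Both sides are continuous in the vectors $A\Omega$, $A^*\Omega$, $B\Omega$ and $B^*\Omega$, so Kaplansky's density theorem extends it to $\cM$. Finally, the vector of a KMS state is separating, and the dynamics is its rescaled modular group \cite[Corollary 5.3.9 and Theorem 5.3.10]{BR97}. This proves (iii).
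\end{proof}

\begin{thebibliography}{GNRS20}

\bibitem[Agm82]{Agm82} S. Agmon. \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press, 1982.

\bibitem[Ale76]{Ale76} R. Alexander. Time evolution for infinitely many hard spheres. \emph{Comm. Math. Phys.} 49 (1976).

\bibitem[BR97]{BR97} O. Bratteli and D. W. Robinson. \emph{Operator Algebras and Quantum Statistical Mechanics 2}. Second edition, Springer, 1997.

\bibitem[Buc18]{Buc18} D. Buchholz. The resolvent algebra of non-relativistic Bose fields: observables, dynamics and states. \emph{Comm. Math. Phys.} 362 (2018).

\bibitem[Buc26]{Buc26} D. Buchholz. Resolvent algebras and limit states of interacting canonical ensembles. arXiv:2607.10283.

\bibitem[CG08]{CG08} F. Conrad and M. Grothaus. $N/V$-limit for Langevin dynamics in continuum. arXiv:0805.2518.

\bibitem[DG99]{DG99} J. Derezi\'nski and C. G\'erard. Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians. \emph{Rev. Math. Phys.} 11 (1999).

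\bibitem[DLL25]{DLL25} A. Deuchert, J. Lampart and M. Lemm. Dynamics and equilibrium states of infinite systems of lattice bosons. arXiv:2505.13170.

\bibitem[GKR07]{GKR07} M. Grothaus, Yu. G. Kondratiev and M. R\"ockner. $N/V$-limit for stochastic dynamics in continuous particle systems. \emph{Probab. Theory Related Fields} 137 (2007).

\bibitem[GNRS20]{GNRS20} M. Gebert, B. Nachtergaele, J. Reschke and R. Sims. Lieb--Robinson bounds and strongly continuous dynamics for a class of many-body fermion systems in $\R^d$. \emph{Ann. Henri Poincar\'e} 21 (2020).

\bibitem[Gra90]{Gra90} G. M. Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. \emph{Comm. Math. Phys.} 132 (1990).

\bibitem[HHW67]{HHW67} R. Haag, N. M. Hugenholtz and M. Winnink. On the equilibrium states in quantum statistical mechanics. \emph{Comm. Math. Phys.} 5 (1967).

\bibitem[HLS23]{HLS23} B. Hinrichs, M. Lemm and O. Siebert. On Lieb--Robinson bounds for a class of continuum fermions. arXiv:2310.17736.

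\bibitem[KVS24]{KVS24} T. Kuwahara, T. V. Vu and K. Saito. Effective light cone and digital quantum simulation of interacting bosons. \emph{Nat. Commun.} 15 (2024).

\bibitem[Lan75]{Lan75} O. E. Lanford. Time evolution of large classical systems. In \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Physics 38, Springer, 1975.

\bibitem[LR72]{LR72} E. H. Lieb and D. W. Robinson. The finite group velocity of quantum spin systems. \emph{Comm. Math. Phys.} 28 (1972).

\bibitem[LS26]{LS26} M. Lemm and O. Siebert. On the lattice $\phi^4$ model: Lieb--Robinson bounds and digital quantum simulation. arXiv:2611.41799.

\bibitem[MPP75]{MPP75} C. Marchioro, A. Pellegrinotti and E. Presutti. Existence of time evolution for $\nu$-dimensional statistical mechanics. \emph{Comm. Math. Phys.} 40 (1975).

\bibitem[NT90]{NT90} H. Narnhofer and W. Thirring. Quantum field theories with Galilei-invariant interactions. \emph{Phys. Rev. Lett.} 64 (1990).

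\bibitem[Par84]{Par84} Y. M. Park. Bounds on exponentials of local number operators in quantum statistical mechanics. \emph{Comm. Math. Phys.} 94 (1984).

\bibitem[Par85]{Par85} Y. M. Park. Quantum statistical mechanics for superstable interactions: Bose--Einstein statistics. \emph{J. Stat. Phys.} 40 (1985).

\bibitem[Rue70]{Rue70} D. Ruelle. Superstable interactions in classical statistical mechanics. \emph{Comm. Math. Phys.} 18 (1970).

\bibitem[Sie24]{Sie24} O. Siebert. On the thermodynamic limit of interacting fermions in the continuum. arXiv:2409.10495.

\bibitem[Sie26]{Sie26} O. Siebert. Discontinuity of continuum fermion dynamics. arXiv:2609.34402.

\bibitem[YL22]{YL22} C. Yin and A. Lucas. Finite speed of quantum information in models of interacting bosons at finite density. \emph{Phys. Rev. X} 12 (2022).

\end{thebibliography}

\end{document}
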